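# Global Stability of Delay Difference Equations with Negative Schwarzian, with Applications to Population Models: an Incremental Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the exact range of global stability of $x_{n+1}=x_n-rf(x_{n-d})$ for all increasing $f$ with negative Schwarzian derivative. For every delay $d\ge1$, the equilibrium is globally asymptotically stable if and only if $rf'(0)\le 2\sin(\pi/(4d+2))$, the threshold of the linearized equation. The feedback is factored into a Möbius map and a static block that is cocoercive in logarithmic coordinates. Cocoercivity, applied to consecutive copies of the signal, traps the solutions inside a shrinking family of explicit closed curves. As applications, local stability is shown to imply global stability for Pielou's equation with any delay, and for the delayed logistic map with any delay $d\ge3$.

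## 1 Introduction

Whether local stability implies global stability in population models with delayed regulation is a question going back to Levin and May [2]. In logarithmic coordinates these models take the form
$$x_{n+1}=x_n-rf(x_{n-d}),\tag{1}$$
the discrete counterpart of Wright's equation [3]. Wright's conjecture was proved with computer assistance in [4]. Its extension to nonlinearities with negative Schwarzian was conjectured in [5]; see [6] for progress and for the history of the discrete version. When the term $x_n$ in (1) is replaced by $\alpha x_n$ with $\alpha<1$, the discrete version was conjectured in [7] and disproved in [8].

For (1) itself, with $f'(0)=1$, the best general criterion known to us is that of Tkachenko and Trofimchuk [9], which improves [10]:
$$r<\frac{3}{2(d+1)}+\frac{1}{2(d+1)^2}.$$
This is below the linear threshold for every $d\ge1$. The gap has been closed for particular maps of low dimension: Pielou's equation with $d=1$ [14] and, by computer-assisted proofs, the Ricker map with $d=1$ [11] and the logistic map with $d=1,2$ [12, 13].

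Our argument resembles the one with which Scardovi, Arcak and Sontag [1] prove synchronization. They compare copies of a system, retain from each block only an incremental property, cocoercivity, and let the interconnection supply the missing margin. Here the copies are a solution and its shift by one step. Cocoercivity is applied pointwise instead of in $L_2$, and the margin comes from a family of comparison curves. We borrow the Möbius envelope from [5], the form of the a priori bounds from [3], and the idea of comparing trajectories in a plane from Kaplan and Yorke [15].

The contributions are as follows. i) The sharp criterion is proved for the whole class of increasing nonlinearities with negative Schwarzian, for all delays, including the critical gain. ii) The main theorem needs only an input-output property of the nonlinearity, and no smoothness. iii) The question is settled for Pielou's equation and for the remaining delays of the logistic map. iv) No step is computer-assisted.

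Section 2 fixes the notation and Section 3 states the results, which are proved in Section 4. Section 5 gives a test for the hypotheses, and Section 6 treats the population models.

## 2 Preliminaries and problem statement

Let $d\ge1$ and $r>0$. Let $f$ be continuous on an open interval $I\ni0$, with $xf(x)>0$ for $x\ne0$. A *solution* is a sequence $(x_n)_{n\ge-d}$ in $I$ satisfying (1) for $n\ge0$. An *entire* solution satisfies (1) for all $n\in\mathbb Z$. Zero is *globally asymptotically stable* (GAS) if it is Lyapunov stable and every solution tends to it. Put
$$r_d=2\sin\frac{\pi}{4d+2},\qquad R(x)=\frac{x}{1+x}.$$
If $f'(0)=1$, zero is locally exponentially stable for $r<r_d$ and unstable for $r>r_d$ [2]. The Schwarzian derivative is $\mathcal Sf=f'''/f'-\frac32(f''/f')^2$.

A scalar static block $p$ is cocoercive with gain at least one, in the sense of [1], if $(p(t)-p(t'))^2\le(p(t)-p(t'))(t-t')$.

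**Definition 1.** A function $k$ with $yk(y)>0$ for $y\neq0$ is *log-cocoercive* if both maps $t\mapsto\log|k(\pm e^t)|$ have this property. Equivalently,
$$\frac{k(y)}{k(y')}\le\max\Big\{1,\frac y{y'}\Big\}\qquad\text{whenever }yy'>0.\tag{2}$$

## 3 Main results

**Theorem 1.** *Let $I\supset[-0.63,\infty)$, and write $f=k\circ R$ on $[-0.63,\infty)$. Assume that:*

1. *$|k(y)|\le|y|$;*
2. *$k$ is log-cocoercive;*
3. *$r\le r_d$.*

*Then zero is GAS for (1).*

The slope of $f$ may exceed one. The part of $f$ responsible for this is placed in $R$, which the comparison curves handle exactly.

**Corollary 1.** *Let $f\in C^3(\mathbb R)$ satisfy $f(0)=0$, $f'(0)=1$, $f'>0$ and $\mathcal Sf<0$. Then zero is GAS for (1) if and only if $r\le r_d$.*

## 4 Proof of the main result and corollary

Replacing $f$ by $(r/r_d)f$, we assume $r=r_d$. Fix $B>0$, and let $\mathcal K$ be the set of entire solutions with values in $[-0.63,B]$. It is shift-invariant and compact in the product topology. Our aim is to show that $\mathcal K=\{0\}$. Decimal bounds are rounded in the safe direction.

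### 4.1 A priori bounds

**Lemma 1.** *(a) Every solution is bounded and eventually lies in $[-0.63,\infty)$. Solutions with small initial data stay in that interval and are uniformly bounded.*

*(b) Every $x\in\mathcal K$ satisfies $x_n\le M^*$, where $M^*=0.8$ if $d=1$ and $M^*=0.91$ if $d\ge2$.*

*Proof.* For $0<\eta\le1$ let
$$\phi(\eta)=\sup_{s\ge0}\Big\{-s+r\sum_{l=0}^dR(s+lr\eta)\Big\}.$$
Suppose that $f(x_j)\le\eta$ along a solution, and that $x_n\le x_{n-1}$ with $n\ge2d+1$. Then $s=x_{n-d-1}\ge0$ and $x_{n-d-1-l}\le s+lr\eta$. Summing the last $d+1$ steps gives
$$x_n\ge-\phi(\eta).\tag{3}$$
Substituting $s=\eta s'$ and using the concavity of $R$ shows that $\phi(\eta)/\eta$ is nonincreasing. We claim that
$$\phi(1)<0.63,\qquad \phi(4/9)\le0.363\ \ (d=1),\qquad \phi(0.475)\le0.402\ \ (d\ge2).\tag{4}$$

If $d=1$, then $r=1$ and the expression in braces is concave in $s$. For $\eta=1$ it is at most $\frac12+\frac s4-\frac{s^2}{1+s}<0.63$. For $\eta=4/9$, its value at $s=1/4$ is below $0.36$ and its slope there lies in $(-0.012,0)$.

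If $d\ge2$, put $T=(d+\frac12)r$. Then $r^2\le0.382$, and $\arcsin(r/2)\ge\frac r2(1+r^2/24)$ gives the upper bound in $1.545\le T\le1.571-0.064r^2$. Since $R$ is concave and increasing, the trapezoidal rule bounds the expression in braces by
$$\Phi(s)=-s+\frac r2R(s)+T-\frac1\eta\log\frac{1+s+T\eta}{1+s}.$$
For $\eta=1$ we have $\Phi'<0$ and $\Phi(0)<0.627$. For $\eta=0.475$ we have
$$\Phi(0)\le0.3975-0.0268r^2,\qquad \Phi'(s)\le-1+\frac{0.9+r/2}{1+1.57s}.$$
Hence $\Phi\le0.3975-0.0268r^2+(r/2-0.1)_+^2/3.14\le0.402$. This proves (4).

(a) The value $\eta=1$ is always allowed. By (3), for $n\ge2d+1$ a value below $-0.63$ can only be reached by an upward step. A solution that stayed below $-0.63$ would therefore increase to a zero of $f$, which is impossible. So it enters $[-0.63,\infty)$ and remains there. Afterwards, $x_n>x_{n-1}$ implies $x_{n-d-1}<0$, so $x_n<(d+1)r|R(-0.63)|$. The same bounds apply to small initial data.

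(b) Let $M$ and $-m$ be the extreme values on $\mathcal K$. If either vanishes, all elements of $\mathcal K$ are monotone, hence zero. Otherwise put $\eta=R(M)$ and $w=1-m$. By (3), $m\le\phi(\eta)$. For $s\ge0$ and $x\ge\max\{-s,-m\}$ we have $-f(x)\le\min\{m,s\}/w$. The argument for (3), applied at the maximum, gives
$$M\le\sup_{s\ge0}\Big\{-s+\frac rw\sum_{l=0}^d\min\Big(m,\,s+\frac{lrm}w\Big)\Big\}.$$

For $d=1$ this yields $M\le m(1+m)/(1-m)$, so $m/\eta\ge(1+m^2)/(1+m)>0.828$. Since $\phi(4/9)/(4/9)<0.817$, we get $\eta<4/9$.

For $d\ge2$ put $t=(m-s)_+$. By convexity, and because $(d+1)r>1$,
$$\frac rw\sum_{l=0}^d\Big(t-\frac{lrm}w\Big)_+\ge\frac{t^2}{2m}+\frac{rt}{2w}.$$
Using $-s\le t-m$ and maximizing over $t$,
$$\frac Mm\le\frac Tw+\frac{r^2}{8w^2}-\frac12\le\frac{P}{w^2},\qquad P=0.048+1.547w-\frac{w^2}2.$$
Moreover,
$$w^2-(w-0.152)P=\tfrac w2\big[(w-0.623)^2-0.013841\big]+0.007296>0.$$
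Thus $m/\eta=m+m/M>0.848>\phi(0.475)/0.475$, and $\eta<0.475$. In both cases $M\le M^*$. ∎

### 4.2 Comparison curves

**Definition 2.** Let $X>-1$ be smooth and $2\pi$-periodic. Let $\omega>0$ and $\lambda=d\omega+\delta$ with $\delta>0$, and put $Y(\theta)=R(X(\theta-\lambda))$. We call $X$ a *comparison curve* if the following hold.

**(C1)** $X$ is strictly monotone between consecutive extremum points $\theta_j$. Here $\theta_0$ is a maximum, $\theta_{j+2}=\theta_j+2\pi$, and $\theta_{j+1}-\theta_j\ge\lambda+\omega$.

**(C2)** $X(\theta+\omega)-X(\theta)=-rZ(\theta)$, where $Z=\rho Y$ and $\rho(\theta)>1$. The zeros of $Y$ are points $z_j\in(\theta_j-\omega,\theta_j)$. Thus $|Y|$ increases on $J_j=(z_j,\theta_j+\lambda]$.

**(C3)** $\log|Y|$, and $\log|X-X(\theta')|$ for each $\theta'$, are strictly concave on the intervals where they are finite.

**(C4)** If $\theta-\omega<\theta<\varphi$ lie in $J_j$ and $|Y(\varphi)|\ge|Z(\theta)|$, then
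$$\frac{Y(\varphi)}{Y(\varphi-\omega)}<\frac{Z(\theta)}{Z(\theta-\omega)}.$$

**(C5)** If $z_j<\theta\le\theta_j$, then
$$\frac{Y(\theta+\delta+\omega)}{Y(\theta+\delta)}\le\frac{Z(\theta+\omega)}{Z(\theta)}.$$

Let the *phase* $\vartheta_j(x)\in[\theta_j,\theta_{j+1}]$ be the inverse of $X$ on that interval, extended by constants outside the range of $X$. Define
$$B_0(x)=\min\{x,X(\vartheta_0(x)+\omega)\},\qquad B_1(x)=\max\{x,X(\vartheta_1(x)+\omega)\}.$$
Consider two properties, each required of all $x\in\mathcal K$ and all $n$:

- $(P_0)$: $x_n\le X(\theta_0)$, and $x_{n+1}\ge B_0(x_n)$ whenever $\vartheta_0(x_n)<\theta_0+\lambda$.
- $(P_1)$: $x_n\ge X(\theta_1)$, and $x_{n+1}\le B_1(x_n)$ whenever $\vartheta_1(x_n)<\theta_1+\lambda$.

**Lemma 2.** *If $(P_0)$ holds for a comparison curve, then for all $x\in\mathcal K$ and all $n$,*
$$X(\theta_1)<x_n<X(\theta_0),\qquad B_0(x_n)<x_{n+1}<B_1(x_n).\tag{5}$$

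*Proof.* Put $y_n=R(x_{n-d})$, so that $x_{n+1}-x_n=-rk(y_n)$. Note that $x_{n+1}\ge B_0(x_n)$ implies
$$\vartheta_0(x_{n+1})\le\vartheta_0(x_n)+\omega.\tag{6}$$
Note also that $Y$ decreases on $[\theta_0+\lambda,\theta_1+\lambda]$ and vanishes at $z_1$.

*Step 1: $x_1>B_0(x_0)$ whenever $\theta=\vartheta_0(x_0)\ge\theta_0+\lambda$.*

By $(P_0)$ and induction over phase intervals of length $\omega$, we may assume (6) for all steps that start at a phase below $\theta-\omega$. Going backwards gives $\vartheta_0(x_{-j})\ge\theta-j\omega$. Hence $y_0\le Y(\theta+\delta)<Y(\theta)$.

If $\theta\ge z_1$, then $y_0<0$ and $x_1>x_0$. Otherwise $k(y_0)<Y(\theta)\le Z(\theta)$, and $x_1>X(\theta+\omega)$. This proves the claim, and (6) holds for all steps.

Every step from a value below $X(\theta_1)$ goes up, and every step from another value ends at or above $X(\theta_1)$. Considering the minimum on $\mathcal K$ gives $x_n\ge X(\theta_1)$.

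*Step 2: $x_1<B_1(x_0)$ whenever $\theta=\vartheta_1(x_0)<\theta_1+\lambda$.*

Put $\varphi_n=\vartheta_0(x_{n-d})+\lambda$. By (6),
$$y_n=Y(\varphi_n),\qquad\varphi_n\le\varphi_{n-1}+\omega,\qquad\varphi_n\ge\vartheta_0(x_n)+\delta.$$
Suppose the claim fails, and choose a failing step whose phase $\theta$ is within $\omega$ of the infimum of such phases. Then $x_1\ge X(\theta+\omega)$, so $y_0\le k(y_0)\le Z(\theta)<Y(\theta)<0$. It follows that $\varphi_0>\theta$ and $\varphi_{-1}\ge\varphi_0-\omega>\theta-\omega$.

*Case A: $x_{-1}\ge X(\theta-\omega)$.* Then $k(y_{-1})\ge Z(\theta-\omega)$. By (C1), $\theta-\omega\ge\theta_0+\lambda$, so $y_{-1}<Y(\theta-\omega)$.

If $\theta-\omega\le z_1$, this gives $k(y_{-1})<Z(\theta-\omega)$, a contradiction. If $\theta-\omega>z_1$, then $y_{-1}<0$, and cocoercivity (2) gives
$$\frac{Z(\theta)}{Z(\theta-\omega)}\le\frac{k(y_0)}{k(y_{-1})}\le\frac{Y(\varphi_0)}{Y(\varphi_0-\omega)}.$$
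This contradicts (C4).

*Case B: $x_{-1}<X(\theta-\omega)$.* If $\theta-\omega\ge\theta_1$, the step from $x_{-1}$ fails at a phase below $\theta-\omega$, contrary to our choice. So $\theta-\omega<\theta_1$, and $\theta'=\vartheta_0(x_{-1})\in(\theta-\omega,\theta_1]$.

Now $X(\theta'+\omega)>x_0\ge B_0(x_{-1})$, which forces $B_0(x_{-1})=x_{-1}<X(\theta'+\omega)$. Hence $\theta'>z_1$. Since $\varphi_{-1}\ge\theta'+\delta$, we have $y_{-1}<0$ and $x_0>x_{-1}$. By (2) and (C3),
$$\frac{k(y_0)}{k(y_{-1})}\le\frac{Y(\theta'+\delta+\omega)}{Y(\theta'+\delta)}.$$
On the other hand, $\Xi=X-X(\theta')$ is positive on $[\theta,\theta'+2\omega]\subset[\theta_1,\theta_2]$, and $\theta<\theta'+\omega$. By (C3),
$$\frac{k(y_0)}{k(y_{-1})}=\frac{x_1-x_0}{x_0-x_{-1}}\ge\frac{\Xi(\theta+\omega)}{\Xi(\theta)}-1>\frac{\Xi(\theta'+2\omega)}{\Xi(\theta'+\omega)}-1=\frac{Z(\theta'+\omega)}{Z(\theta')}.$$
This contradicts (C5).

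Thus $(P_1)$ holds. The argument used only that $R$ is increasing with $R(0)=0$, so it can be repeated with all signs reversed. The four steps together give the strict bounds on $x_{n+1}$ in (5), and these imply the strict bounds on the range. ∎

### 4.3 An explicit family of curves

Take $(\varepsilon_0,\kappa)=(0.27,\,1.35)$ if $d=1$, and $(\varepsilon_0,\kappa)=(1/3,\,1)$ if $d\ge2$. For $0<\varepsilon\le\varepsilon_0$ put
$$h=\varepsilon^2,\qquad\sin\frac\omega2=\frac r{2(1+\kappa h)},\qquad c=\cos\frac\omega2,\qquad a=\frac\varepsilon c.$$
Let $\nu$ be the smaller root of $\Pi(\nu)=4h\nu^2-(4c^2+(1+h)^2)\nu+4c^2$. Set
$$C=\cos\sigma=\frac{\nu h}c,\quad\mu=\frac{1-a^2cC}{1-h},\quad A=1+h-2cC,\quad g=\tan\gamma=\frac A{2c\sin\sigma},$$
with $\sigma,\gamma\in(0,\pi/2)$. Finally, define
$$U(\theta)=\mu\,\frac{1+h+2\varepsilon\cos(\theta+\sigma)}{1+a\cos\theta},\qquad X(\theta)=U\Big(\theta-\frac\omega2\Big)-1,\qquad\lambda=\sigma-\frac\omega2.$$

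**Lemma 3.** *For $0<\varepsilon\le\varepsilon_0$, $X$ is a comparison curve. It depends continuously on $\varepsilon$ and tends uniformly to zero as $\varepsilon\to0$.*

*Proof.* The last two assertions are clear from the formulas.

*Identities.* The equation $\Pi(\nu)=0$ is equivalent to $(2c\mu-C)A=2c\sin^2\sigma$. Put $D=1+h+2\varepsilon\cos\theta$. Then
$$Y(\theta)=1-\frac1{U(\theta-\sigma)}=\frac{a\sin\sigma}{\mu g}\cdot\frac{\cos\theta+\varepsilon-g\sin\theta}{D}.$$
The product of the denominators of $U(\theta\pm\omega/2)$ is $D-a^2\sin^2\theta$. The addition formulas give
$$X(\theta+\omega)-X(\theta)=-4\varepsilon\mu\sin\sigma\sin\frac\omega2\cdot\frac{\cos\theta+\varepsilon-g\sin\theta}{D-a^2\sin^2\theta}.$$
So the identity in (C2) holds with
$$\rho=\frac{\rho_0D}{D-a^2\sin^2\theta},\qquad\rho_0=\frac{\mu^2A}{(1+\kappa h)\sin\sigma}.$$

*Parameter bounds.* The following bounds hold for all $\varepsilon\le\varepsilon_0$.

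| | $d=1$ | $d\ge2$ |
|---|---|---|
| $\omega$ | $[0.945,\ \pi/3]$ | $(0,\ \pi/5]$ |
| $c^2$ | $[0.75,\ 0.793]$ | $[0.904,\ 1)$ |
| $a^2/(1-a^2)\le$ | $1.39h$ | $1.262h$ |
| $a^2\le$ | $0.093$ | $0.123$ |
| $\nu$ | $(0.75,\ 0.78)$ | $(0.78,\ 0.825)$ |
| $\sin\sigma\ge$ | $0.9978$ | $0.9953$ |
| $g\in[g_1,g_2]$ | $[0.538,\ 0.58]$ | $[0.46,\ 0.53]$ |
| $\log\rho_0\ge\beta a^2$ | $\beta=0.05$ | $\beta=0.24$ |
| $\delta\ge\delta_0$ | $\delta_0=1.19h$ | $\delta_0=0.54h$ |

Convexity of $\arcsin$ gives $\omega\le\pi/((2d+1)(1+\kappa h))$. We have $a^2/(1-a^2)=h/(c^2-h)$; for $d=1$, the denominator is concave in $h$, so the endpoints suffice. The polynomial $\Pi$ changes sign on the stated intervals. Also
$$\Pi(c^2)=c^2(1-h)\big(4\sin^2(\omega/2)-1+h\big)<0.$$
Hence $\nu<c^2$, and $1+h\le\mu\le1/(1-h)$.

Since $A=1-(2\nu-1)h$, the bounds on $g$ follow. Moreover $\rho_0\ge(1+h)^2A/(1+\kappa h)$, which is at least $1+0.071h$ for $d=1$ and $1+0.277h$ for $d\ge2$.

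Finally, $\delta=\frac\pi2-(d+\frac12)\omega-\arcsin C$ and $\arcsin C\le C/\sin\sigma$. The difference $\frac\pi2-(d+\frac12)\omega$ is at least $\frac{\pi h}{2(1+h)}$ for $d\ge2$. For $d=1$ it is at least $3(\frac12-\sin\frac\omega2)/c$. This gives the last row.

*(C1) and (C2).* The derivative $U'$ is a negative multiple of $\cos\theta+a-g\sin\theta$. Modulo $2\pi$, the points $\theta_j-\omega/2$ are therefore
$$-\gamma\pm\big(\tfrac\pi2+\arcsin(a\cos\gamma)\big),$$
and the $z_j$ are given by the same formula with $\varepsilon$ in place of $a$. Thus $\theta_{j+1}-\theta_j\ge\pi-2\arcsin a>2.4>\lambda+\omega$, and
$$\Big|\theta_j-z_j-\frac\omega2\Big|\le\frac{a(1-c)}{\sqrt{1-a^2}}\le\begin{cases}0.043,&d=1,\\0.03\,\omega,&d\ge2.\end{cases}\tag{7}$$

*(C3).* Up to translation, both functions have the form
$$\Psi=\text{const}\cdot\frac{\sin\frac{\theta-z}2\sin\frac{\theta-z'}2}{q},\qquad q=1+a'\cos\theta,\quad 0<a'\le0.6.$$
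We have $-(\log q)''=(q-1+a'^2)/q^2\le1/(4(1-a'^2))\le0.391$. Therefore
$$-(\log|\Psi|)''\ge\tfrac14\csc^2\tfrac{\theta-z}2+\tfrac14-0.391>0.$$
Write $L=(\log|Y|)'$ and $\ell=\log\rho$. Since $\csc^2t\ge t^{-2}+\frac13$, we also obtain
$$-L'(\theta)\ge(\theta-z_j)^{-2}-0.058\qquad\text{on }J_j.\tag{8}$$

*A coordinate on $J_j$.* Translation by $\pi$ changes the signs of $\varepsilon$ and $Y$. So we treat both arcs as $J_0\subset(-\pi,0)$, allowing $\varepsilon$ to have either sign. Put
$$u=-\frac{\cos\theta+\varepsilon}{\sin\theta},\qquad V=1+u^2,\qquad W=\sqrt{V-h}.$$
Then $u=-g$ at $z_0$, and
$$u'=\frac{V}{1+\varepsilon u/W},\qquad Y=\text{const}\cdot\frac{u+g}{W+\varepsilon u},\qquad\ell=\log\rho_0-\log\Big(1-\frac{a^2}V\Big).$$
Differentiation gives
$$L=\frac{V(1-h-gu-\varepsilon gW)}{(u+g)(W+\varepsilon u)^2},$$
$$\Lambda:=-\partial_u\log L=\frac{1+\varepsilon u/W}{(1-h)/g-u-\varepsilon W}+\frac1{u+g}+\frac{2\varepsilon}{WV}.$$
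The first denominator in $\Lambda$ is positive in the interior of $J_0$.

*(C4).* We first show that
$$-\frac{L'}L(t')>\max\Big\{0,-\frac{\ell'}\ell(t)\Big\}\qquad\text{for }t\le t'\text{ in the interior of }J_0.\tag{9}$$
If $u(t)\le0$, then $\ell'(t)\ge0$ and (C3) suffices. For $u>0$, dropping the $u^4$ term and applying the arithmetic-geometric mean inequality gives
$$-\frac{\partial_u\ell}{\ell}\le\frac{2u}{(V-a^2)(1+\beta V)}<\chi,$$
where $\chi=0.98$ for $d=1$ and $\chi=0.8$ for $d\ge2$.

If $\varepsilon>0$, then $\Lambda\ge\frac1{1/g-u}+\frac1{u+g}\ge\frac{4g}{1+g^2}>1.5$, and $u'(t')\ge\frac34u'(t)$. This proves (9).

If $\varepsilon=-\epsilon<0$, then $u'$ increases for $u\ge0$, so it suffices to prove $\Lambda\ge\chi$ there. Let $F$ be the first term of $\Lambda$, and put $b=2\varepsilon_0/\sqrt{1-\varepsilon_0^2}$. Then
$$\Lambda\ge F+G,\qquad G(u)=\frac1{u+g_2}-\frac b{V^{3/2}}.$$

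For $u\ge1$, the bounds $u\le W\le u+0.415$ give
$$F\ge\frac1{u^*-u},\qquad u<u^*=\frac{1+\epsilon}g+\frac{0.415\epsilon}{1-\epsilon}.$$
Here $u^*\le2.515$ for $d=1$, and $u^*\le3.107$ for $d\ge2$. Hence $\Lambda\ge4/(u^*+g_2)-b/2^{3/2}$, which exceeds $1.09$ and $0.84$ respectively.

For $0\le u\le1$, use $W\le1+0.415u$, $\epsilon u/W\le bu/2$, and $(1-\epsilon^2)/g+\epsilon\le1/g_1+g_1/4$. These give
$$F\ge\frac{1-0.281u}{1.994-0.887u}\quad(d=1),\qquad F\ge\frac{1-0.354u}{2.29-0.861u}\quad(d\ge2).$$
Both lower bounds increase with $u$. The function $G$ decreases, because
$$3b\cdot\frac uV\cdot\frac{u+g_2}V\cdot\frac{u+g_2}{\sqrt V}\le\frac{3b}4\Big(g_2+\sqrt{1+g_2^2}\Big)\sqrt{1+g_2^2}<0.998.$$
For $d\ge2$ we get $\Lambda\ge0.436+G(1)>0.83$. For $d=1$ we get $\Lambda\ge0.501+G(\frac12)>1.02$ on $[0,\frac12]$, and $\Lambda\ge0.554+G(1)>0.988$ on $[\frac12,1]$. This proves (9).

Now take $\theta,\varphi$ as in (C4), and put $H(t)=\int_0^{\varphi-\theta}L(t+s)\,ds$. By (9), both $H$ and $H/\ell$ strictly decrease on $[\theta-\omega,\theta]$. The hypothesis says that $H(\theta)\ge\ell(\theta)$, and the conclusion says that
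$$H(\theta-\omega)-H(\theta)>\ell(\theta-\omega)-\ell(\theta).$$
This is clear if the right side is nonpositive. Otherwise, the left side exceeds $H(\theta)/\ell(\theta)\ge1$ times the right side.

*(C5).* Since $L$ decreases, it suffices to prove
$$\int_0^{\delta_0}\big[L(\theta+s)-L(\theta+s+\omega)\big]ds\ge\ell(\theta)-\ell(\theta+\omega).\tag{10}$$
By (8) and Jensen's inequality, the left side is at least
$$\delta_0\Big(\frac1\xi-\frac1{\xi+\omega}-0.058\,\omega\Big),\qquad\xi=\theta_j-z_j+\frac{\delta_0}2.$$
Let $t=\arctan u(\theta+\omega)$. The function $\ell$ increases for $u<0$ and is largest at $u=0$. So the right side of (10) is nonpositive if $t\le0$, and is otherwise at most $a^2\sin^2t/(1-a^2)$.

For $d=1$, (7) gives $\xi\le\frac{\pi/6}{1+1.35h}+0.043+0.595h\le0.567$. The left side of (10) is then at least $1.23h$. Since $u<2.515$ for either sign of $\varepsilon$, the right side is at most $1.21h$.

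For $d\ge2$, (7) gives $\xi\le\frac{0.106\pi}{1+h}+0.27h\le0.334$, and the left side is at least $1.64h\omega$. The function $\arctan u$ equals $-\gamma\le-0.431$ at $z_j$ and has derivative at most $3/2$. Thus $t\le2.295\omega-0.431\le1.61\omega$. Since $\sin^2t\le0.73t$, the right side is at most $1.49h\omega$. ∎

### Proof of Theorem 1

We first verify $(P_0)$ at $\varepsilon=\varepsilon_0$. Write the numerator of $U$ as $p_0+p_1\cos\theta-p_2\sin\theta$, and put $U^*=1+M^*$. The set $\{X\ge M^*\}$ is an arc of length $2\arccos Q$, where
$$Q=\frac{U^*-p_0}{\sqrt{(aU^*-p_1)^2+p_2^2}}.$$
The parameter bounds give the following values.

| | $p_0\ge$ | $p_1\le$ | $p_2\ge$ | $a\ge$ | $Q\le$ | arc length $\ge$ | $\lambda\le$ |
|---|---|---|---|---|---|---|---|
| $d=1$ | 1.151 | 0.039 | 0.578 | 0.303 | 0.846 | 1.12 | 1.10 |
| $d\ge2$ | 1.234 | 0.073 | 0.737 | 1/3 | 0.729 | 1.50 | 1.49 |

So the arc is longer than $\lambda$. By Lemma 1, $x_n\le M^*<X(\theta_0)$. If $\theta=\vartheta_0(x_n)<\theta_0+\lambda$, then $\theta-\lambda$ lies in the arc. Hence $Z(\theta)\ge R(M^*)\ge f(x_{n-d})$, which means $x_{n+1}\ge X(\theta+\omega)$. This is $(P_0)$.

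Let $\mathcal E$ be the set of $\varepsilon\in(0,\varepsilon_0]$ for which $(P_0)$ holds. By Lemmas 2 and 3, (5) holds on $\mathcal E$. Passing to the limit in (5) shows that $\mathcal E$ is relatively closed. Strictness of (5) and compactness of $\mathcal K$ show that it is relatively open. Thus $\mathcal E=(0,\varepsilon_0]$, and letting $\varepsilon\to0$ gives $\mathcal K=\{0\}$ for every $B$.

By Lemma 1(a), all limit points of the shifts of a solution belong to such a set $\mathcal K$. So every solution tends to zero. If zero were unstable, solutions with initial data tending to zero would reach a fixed distance from zero at times tending to infinity. Their shifts would accumulate at a nonzero element of some $\mathcal K$, which is impossible. ∎

### Proof of Corollary 1

Necessity follows from the linearization. For sufficiency we use the identity
$$\big((k')^{-1/2}\big)''=-\tfrac12(k')^{-1/2}\mathcal Sk.$$

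*Case $f''(0)\ne0$.* Rescaling $x$ by a real factor, we may assume $f''(0)=-2$. Then $k=f\circ R^{-1}$ satisfies $k'(0)=1$, $k''(0)=0$ and $\mathcal Sk<0$. So $(k')^{-1/2}$ is convex with its minimum at zero, and $k'$ decreases as $|y|$ increases. Therefore $0<k'(y)\le k(y)/y\le1$, and Theorem 1 applies.

*Case $f''(0)=0$.* The same identity shows that $f$ is bounded and log-cocoercive, with $|f(x)|<|x|$ for $x\ne0$. Solutions are bounded as in Lemma 1(a). Let $\mathcal K$ now consist of the entire solutions in $[-B,B]$.

Assume $r=r_d$ as before, replace $R$ by the identity, and take $X=\alpha\cos\theta$ with $\omega=\pi/(2d+1)$ and $\lambda=d\omega$. Conditions (C1)–(C5) hold, except that $\rho=1$ and $\delta=0$.

In the proof of Lemma 2, the inequality $|k(y)|<|y|$ supplies every required strict inequality, with one exception. In Step 1, at $\theta=z_1$, equality $x_1=x_0$ could occur, and symmetrically after reversing signs. The weak inequality is enough to complete all four steps. But equality forces $x_{-d}=X(z_1-d\omega)$, and hence equality in (6) for the preceding $d$ steps. Then $x_0=B_0(x_{-1})$ at phase $z_1-\omega$, where the inequality has been shown to be strict. So (5) holds.

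For large $\alpha$, the arc $\{X\ge B\}$ is longer than $\lambda$, which gives $(P_0)$. We conclude as in Theorem 1 by letting $\alpha\to0$. ∎

## 5 Discussion and extensions

Theorem 1 does not require a negative Schwarzian. If $f$ is $C^1$ with $f'(0)=1$, its first two assumptions are equivalent to
$$0\le\frac{xf'(x)}{f(x)}\le\frac1{1+x}\qquad(x\ge-0.63,\ x\ne0).\tag{11}$$
Indeed, (11) says that the logarithmic slope of $k$ lies in $[0,1]$, and $k(y)/y\to1$ as $y\to0$. We use this test below for a nonlinearity whose Schwarzian changes sign.

The constancy of the gain $r$ is essential to the argument. Inequality (2) compares two evaluations of the same block, so a bound on the size of a time-varying feedback would not suffice.

## 6 Global stability in delayed population models

**Pielou's equation and its relatives.** Consider
$$N_{n+1}=\frac{\alpha N_n}{(1+N_{n-d}^{\,p})^q},\qquad\alpha>1,\quad p,q>0.$$
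The case $p=q=1$ is Pielou's equation [14]. In the variable $\log N$, the nonlinearity is obtained from $\log(1+e^v)$ by affine changes of argument and value. The Schwarzian of that function is $-\frac12(1-\psi^2)<0$, where $\psi=e^v/(1+e^v)$. By Corollary 1, for every $d\ge1$ the positive equilibrium is GAS among positive solutions if and only if
$$pq\,(1-\alpha^{-1/q})\le r_d.$$
The Ricker nonlinearity $e^v-1$ has Schwarzian $-\frac12$ and is covered in the same way.

**The delayed logistic map.** Consider
$$N_{n+1}=(1+r)N_n(1-N_{n-d}),\qquad d\ge3,\quad 0<r\le r_d<0.446.$$
The variable $v=\log(N(1+r)/r)$ satisfies (1) with nonlinearity
$$F(v)=-\frac1r\log\big(1-r(e^v-1)\big).$$
Put $b=(1+r)/2$ and $x=-bv$. Since $F'>0$, condition (11) says that $G=F-v(1-bv)F'$ has the sign of $v$ for $v\le0.63/b$. We have $G(0)=0$ and
$$G'=\frac{2bvF'}{1-r(e^v-1)}\,\big[bv-r(e^v-1)\big].$$
The bracket is concave, vanishes at zero, and is negative for $v<0$. At $v=0.63/b$ it equals $0.63-r(e^{1.26/(1+r)}-1)$. This decreases with $r$ on $(0,0.446]$ and is positive at $r=0.446$. In particular, that point lies in the domain of $F$, and $G'\ge0$ on the required range.

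Theorem 1 shows that the equilibrium $r/(1+r)$ is stable and attracts every solution that remains positive. The same statement for $d=1$, $r\le1$ and for $d=2$, $r\le(\sqrt5-1)/2$ is proved in [12, 13]. Together these settle the question for every delay $d\ge1$.

## 7 Conclusion and future work

For increasing nonlinearities with negative Schwarzian, the linearization of (1) determines global stability at every delay. The proof combines an incremental property of the static block with explicit comparison curves for its Möbius envelope. We have not treated non-monotone feedback, for which (2) fails. It also remains to identify the nonlinearities for which the conclusion survives a damping factor, since by [8] a negative Schwarzian is then insufficient.
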